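\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{nonu-theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{properties}[theorem]{Properties}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\pr}{pr}
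\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{Rationality of cycles and the $u$-invariant of $C_n$ fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which algebraic cycles become rational over the function field of a smooth projective variety $X$ in characteristic zero. Vishik's ``main tool lemma'' says that no new cycles of small codimension appear when $X$ is a quadric. We prove such a statement, up to numerical equivalence modulo a prime, under a hypothesis on the cobordism class of $X$ alone. As an application, every even positive integer $u\le 2^n$, and every $u=2^r+1\le 2^n$ with $r\ge3$, is the $u$-invariant of a $C_n$ field. The proof rests on an isomorphism of formal group laws that degenerates to zero where the height jumps.
\end{abstract}

\maketitle

%==============================================
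\section*{Introduction}
%==============================================

A field $K$ is $C_n$ if every form of degree $d$ over $K$ in more than $d^n$ variables has a nontrivial zero \cite{Lang}. The $u$-invariant of such a field, that is, the largest dimension of an anisotropic quadratic form, is at most $2^n$. Kaplansky \cite{Kap} conjectured that a finite $u$-invariant is always a power of $2$. Merkurjev \cite{Mer} disproved this by realizing all even numbers, and odd values were found by Izhboldin \cite{Izh}, Vishik \cite{Vi09} and Karpenko \cite{Kar}. Their fields are built as towers of function fields, with a view to quadratic forms only. The constructions leave open whether Kaplansky's conjecture holds for $C_n$ fields, and more precisely which numbers $u\le 2^n$ are $u$-invariants of $C_n$ fields.

In such a tower one has to keep a given form anisotropic at each step. Vishik does this with his {\em main tool lemma} \cite{Vi07}: if $Q$ is a quadric over $k$ and $2m<\dim Q$, then a cycle class modulo $2$ of codimension $m$ that is defined over $k(Q)$ is already defined over $k$. The lemma was carried over to varieties with a special correspondence by Zainoulline \cite{Zai}, and to norm varieties by Karpenko and Merkurjev \cite{KM}. Lavrenov and Sechin \cite{LS} proved versions for Morava $K$-theory, for quadrics and for norm varieties. All these proofs use the structure of the motive of the variety. To construct a $C_n$ field, one must add points to arbitrary hypersurfaces, however singular, and then one has little more than information about cobordism classes. The degree formulas of Rost and Levine--Morel \cite[\S4.4]{LM} apply in that generality, but they only control zero-cycles on varieties of small dimension. So the question is whether the main tool lemma follows from a condition on cobordism classes. For instance, does it hold for every $\nu_n$-variety, that is, every smooth projective variety of dimension $p^n-1$ whose additive characteristic number is not divisible by $p^2$?

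We answer this affirmatively, for cycles modulo numerical equivalence. Fix a prime $p$. Call a projective scheme $X$ {\em $n$-isotropic} if it receives a morphism from a smooth projective variety whose class in the Lazard ring lies outside the ideal $(p,v_1,\dots,v_{n-1})$. This holds for $\nu_n$-varieties, and for all hypersurfaces of degree $d$ in more than $d^n$ variables (Section~\ref{isotropy}). Our main result is the following (see Theorem~\ref{chow}):

\begin{nonu-theorem}
Let $X$ and $Y$ be smooth projective varieties over a field $k$ of characteristic zero, with $X$ geometrically integral and $n$-isotropic. Let $m<p^{n-1}$. Then for every $y\in\CH^m(Y_{k(X)})$ there is $y_0\in\CH^m(Y)$ such that
$$\deg(y\cdot t)\equiv\deg(y_0\cdot t)\pmod p$$
for all $m$-dimensional cycles $t$ on $Y$ over an algebraic closure of $k(X)$.
\end{nonu-theorem}

If $Y$ is projective homogeneous, this says that $y$ and $y_0$ agree modulo $p$ over the algebraic closure. For $p=2$ the bound on $m$ is optimal (Example~\ref{sharp}). For the particular varieties $X$ that they treat, \cite{Vi07}, \cite{Zai} and \cite{KM} give finer conclusions, in some cases in a larger range; what is new here is that $X$ is arbitrary. One consequence is an index reduction theorem: a division algebra whose degree divides $p^{n-1}$ remains a division algebra over $k(X)$ (Corollary~\ref{index}).

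The range $m<2^{n-1}$ turns out to be exactly what the problem on $u$-invariants requires (see Theorem~\ref{uinv}):

\begin{nonu-theorem}
Let $1\le u\le 2^n$, and suppose that $u$ is even or that $u=2^r+1$ with $r\ge3$. Then every field of characteristic zero is contained in a $C_n$ field of $u$-invariant $u$.
\end{nonu-theorem}

Thus Kaplansky's conjecture fails for $C_n$ fields as soon as $n\ge3$, and for even values the inequality $u\le2^n$ is the only constraint. The other odd values are not treated here. Nor do we control the transcendence degree of our fields; in particular, we do not decide whether the conjecture holds for fields of finite transcendence degree over an algebraically closed field.

The main step is to find on $X$ a class in the Morava $K$-theory of height $n-1$ that is defined over $k$ and has the intersection numbers of a point (Theorem~\ref{virtual}). We obtain it by deforming a formal group law of height at least $n$ to one of height $n-1$. Such deformations are a familiar way of comparing adjacent heights in homotopy theory; see \cite{AMS} and \cite{Tor}. In Section~\ref{chowsec} we pass to Chow groups, in Section~\ref{fields} we construct the fields, and in Section~\ref{examples} we give examples that show the limits of the statements.

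%==============================================
\section{Reminders on algebraic cobordism}\label{cobordism}
%==============================================

In this section we collect the facts that we need from \cite{LM}. Throughout the paper, $k$ is a field of characteristic zero, schemes are quasi-projective over $k$ or over an extension of $k$, and a variety is an integral scheme. An algebraic closure of a field $E$ is denoted by $\bar E$.

\subsection{The theory attached to a formal group law}

Let $\Omega_*(W)$ be the algebraic cobordism of a scheme $W$, graded by dimension. For smooth $W$ it is a ring, which we write as $\Omega^*(W)$ when it is graded by codimension. Let $\LL=\bigoplus_{i\ge0}\LL_i$ be the Lazard ring; here $\LL_0=\Z$.

\begin{properties}\label{props}
\begin{enumerate}
\item\label{point} One has $\Omega_*(\Spec k)=\LL$, compatibly with extensions of $k$ \cite[Theorem~1.2.7]{LM}. The class $[V]\in\LL$ of a smooth projective variety is determined by its Chern numbers.
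\item\label{loc} The group $\Omega_*(W)$ is generated by the classes $[V\to W]$ of projective morphisms from smooth varieties. For $D\subset W$ closed, the sequence
$$\Omega_*(D)\to\Omega_*(W)\to\Omega_*(W\setminus D)\to0$$
is exact \cite[Lemma~2.5.11, Theorem~3.2.7]{LM}.
\item\label{degree} Let $W$ be a smooth variety, and choose a resolution $\tilde Z\to Z$ of each closed subvariety $Z\ne W$. Write $[\tilde Z]$ for the class of $\tilde Z\to W$. Then $\Omega^*(W)$ is generated over $\LL$ by $1$ and the classes $[\tilde Z]$. If $b:W'\to W$ is projective and birational, with $W'$ smooth, then $b_*(1)-1$ is a linear combination of the $[\tilde Z]$ \cite[Theorem~4.4.7]{LM}.
\item\label{tochow} There is a surjection of graded rings $\Omega^*(W)\to\CH^*(W)$ for smooth $W$, compatible with pullback, pushforward and extension of the base field \cite[Theorem~1.2.19]{LM}.
\end{enumerate}
\end{properties}

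The classes $[\tilde Z]$ have positive codimension, so they are nilpotent. Hence $b_*(1)$ is a unit in~(\ref{degree}), and $b_*$ is surjective by the projection formula.

A formal group law $F$ over a commutative ring $R$ is classified by a homomorphism $\LL\to R$, and we put
$$\Omega_F(W)=\Omega^*(W)\otimes_\LL R.$$
These rings have pullbacks, pushforwards and Chern classes. For $W$ smooth and projective we write $\int_W:\Omega_F(W)\to R$ for the pushforward to the base field. For a smooth variety $W$, the {\em rank} $\rk(y)\in R$ of $y\in\Omega_F(W)$ is its restriction to the generic point. If $y$ is written as in Properties~\ref{props}(\ref{degree}), then $\rk(y)$ is the coefficient of $1$. Since a point has no classes of positive codimension, we also have
\begin{equation}\label{rank}
\rk(y)=x^*y\quad\text{for every rational point $x$ of $W$.}
\end{equation}

\subsection{Change of formal group law}\label{RR}

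Let $\theta:F\to G$ be an isomorphism of formal group laws over $R$. Thus $\theta(T)=\theta_1T+\theta_2T^2+\cdots$ with $\theta_1\in R^\times$, and $\theta(F(S,T))=G(\theta(S),\theta(T))$. For smooth $W$ let
$$\td(W)=\prod_i\frac{x_i}{\theta(x_i)}\in\Omega_F(W)^\times,$$
where the $x_i$ are the Chern roots of the tangent bundle. There are isomorphisms of $R$-algebras
$$\Theta:\Omega_G(W)\overset{\simeq}{\longrightarrow}\Omega_F(W)$$
that commute with pullbacks, send $c_1(L)$ to $\theta(c_1(L))$ for each line bundle $L$, and satisfy the Riemann--Roch formula
\begin{equation}\label{rr}
\Theta(f_*y)\,\td(W)=f_*\big(\Theta(y)\,\td(V)\big)
\end{equation}
for each projective morphism $f:V\to W$ of smooth schemes. See \cite[Theorem~6.9]{Vi19} for the existence of $\Theta$ and \cite[\S2.5]{Pan} for the formula; both go back to the twisting construction of \cite[\S4.1]{LM}. Formula \eqref{rr} determines $\Theta$ on generators, so $\Theta$ commutes with extensions of the base field.

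We will use two special cases of \eqref{rr}. If $W$ is projective, then
\begin{equation}\label{rrpoint}
\int_Wy=\int_W\Theta(y)\td(W).
\end{equation}
If $i:D\to W$ is the inclusion of a smooth divisor with normal bundle $N$, then
\begin{equation}\label{rrdiv}
\Theta(i_*y)=\sum_{j\ge1}\theta_j\;i_*\big(c_1(N)^{j-1}\,\Theta(y)\big),
\end{equation}
where the sum is finite.

%==============================================
\section{Heights and isotropy}\label{isotropy}
%==============================================

From now on we fix a prime $p$. In this section we recall some facts on formal group laws in characteristic $p$, for which we refer to \cite{Laz} and \cite{Haz}. We then introduce the hypothesis of the main theorem.

\subsection{Heights}\label{heights}

Let $v_i\in\LL_{p^i-1}$ be the coefficient of $T^{p^i}$ in the series $[p](T)$ of the universal formal group law. The ring $\LL/p$ is a polynomial ring over $\F_p$ on a set of generators that contains $v_1,v_2,\dots$. For $n\ge1$ put
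$$I(n)=(p,v_1,\dots,v_{n-1})\subset\LL.$$
A formal group law $F$ over a field of characteristic $p$ has {\em height} $r$ if its classifying map kills $I(r)$ but not $v_r$. In that case $[p]_F(T)$ is a power series in $T^{p^r}$. By Lazard's theorem, two laws of the same height over an algebraically closed field are isomorphic.

Let $q=p^r$ with $r\ge1$. The {\em Honda law} $H_r$ over $\F_p$ is the reduction of the law with logarithm $\sum_{i\ge0}T^{q^i}/p^i$. It satisfies
$$[p]_{H_r}(T)=T^q,$$
and its classifying map kills $\LL_i$ unless $q-1$ divides $i$. We write
$$K(r)(W)=\Omega_{H_r}(W).$$
This is algebraic Morava $K$-theory, with the periodicity element set equal to $1$.

\subsection{Isotropic schemes}

We say that a projective $k$-scheme $X$ is {\em $n$-isotropic} if the image of $\Omega_*(X)\to\LL$ is not contained in $I(n)$. This is a variant of Vishik's notion of isotropy for Morava $K$-theory \cite{Vi24}.

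Every $\nu_n$-variety is $n$-isotropic. Indeed, let $d=p^n-1$. An element of $I(n)\cap\LL_d$ is the sum of a multiple of $p$ and of products of elements of positive dimension. The additive characteristic number vanishes on such products and is divisible by $p$ on $\LL_d$. So it is divisible by $p^2$ on $I(n)\cap\LL_d$.

\begin{lemma}\label{systems}
Let $X\subset\PP^{N-1}_k$ be the zero scheme of forms of positive degrees $d_1,\dots,d_s$. If $N>d_1^n+\dots+d_s^n$, then $X$ is $n$-isotropic.
\end{lemma}

\begin{proof}
Let $e_i$ be the largest power of $p$ dividing $d_i$, and put $e=\sum e_i^n$. Then $e\le N-1$. Let $h=c_1(\OO(1))$, and consider the class
$$w=h^{N-1-e}\prod_ic_1(\OO(d_i))\in\Omega^*(\PP^{N-1}).$$
The product is the top Chern class of $\bigoplus\OO(d_i)$, and this bundle has a nowhere vanishing section outside $X$. So $w$ vanishes outside $X$, and it comes from $\Omega_*(X)$ by Properties~\ref{props}(\ref{loc}).

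In $K(n)(\PP^{N-1})$ the class $c_1(\OO(d_i))=[d_i]_{H_n}(h)$ is a nonzero multiple of $h^{e_i^n}$ plus terms of higher order. Since $h^N=0$, the image of $w$ is a nonzero multiple of $h^{N-1}$, the class of a rational point. Therefore $\int w\in\LL$ is not killed by the classifying map of $H_n$. That map kills $I(n)$.
\end{proof}

\begin{lemma}\label{smooth}
Let $X$ be an $n$-isotropic projective $k$-scheme. Then there are a finite extension $k'/k$ of degree prime to $p$, a smooth projective geometrically integral $k'$-variety $V$ that is $n$-isotropic over $k'$, and a $k$-morphism $V\to X$.
\end{lemma}

\begin{proof}
By Properties~\ref{props}(\ref{loc}) there is a morphism $V\to X$ from a smooth projective $k$-variety with $[V]\notin I(n)$. Let $k'=H^0(V,\OO_V)$, so that $V$ is geometrically integral over $k'$. Comparing Chern numbers, we see that $[V]$ is $[k':k]$ times the class of $V$ as a $k'$-variety. Hence neither of these two factors lies in $I(n)$.
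\end{proof}

%==============================================
\section{The case of Morava $K$-theory}\label{morava}
%==============================================

In this section we show that for $r<n$, an $n$-isotropic variety behaves in $K(r)$, numerically, as if it had a rational point. We begin with the isomorphism of formal group laws that makes this work.

\subsection{A degenerating isomorphism}

\begin{lemma}\label{theta}
Let $1\le r<n$, and let $a\in\LL$ with $a\notin I(n)$. There exist an algebraically closed field $M$ of characteristic $p$, a valuation ring $R$ of $M$ with maximal ideal $\mm$, a formal group law $F$ over $R$, and an isomorphism $\theta:F\to H_r$ over $M$, such that:
\begin{enumerate}
\item\label{unit} the classifying map $\LL\to R$ of $F$ sends $a$ to a unit;
\item\label{small} all coefficients of $\theta$ lie in $\mm$.
\end{enumerate}
\end{lemma}

\begin{proof}
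As $\LL/I(n)$ is a polynomial ring over $\F_p$, there is a homomorphism $\phi_0:\LL\to\bar\F_p$ that kills $I(n)$ but not $a$. Let $t$ be a variable. Define $\phi:\LL\to\bar\F_p[t]$ by sending $v_r$ to $t$, and each of the other polynomial generators of $\LL/p$ to its image under $\phi_0$. Since $\phi_0(v_r)=0$, the reduction of $\phi$ modulo $t$ is $\phi_0$.

Let $M$ be an algebraic closure of $\bar\F_p(t)$, and let $R$ be a valuation ring of $M$ that dominates $\bar\F_p[t]_{(t)}$. Let $F$ be the law over $R$ given by $\phi$. Then (\ref{unit}) holds. Over $M$ the law $F$ has height $r$, so there is an isomorphism $\theta=\sum_{j\ge1}\theta_jT^j$ from $F$ to $H_r$.

Put $q=p^r$. We have $[p]_F(T)=g(T^q)$ with $g(S)=tS+\cdots\in R[[S]]$. The identity $\theta\circ[p]_F=[p]_{H_r}\circ\theta$ becomes
$$\sum_{i\ge1}\theta_i\,g(S)^i=\sum_{j\ge1}\theta_j^q\,S^j.$$
Comparing the coefficients of $S^j$ gives
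$$\theta_j^q=t^j\theta_j+\sum_{i<j}c_{ij}\theta_i\qquad\text{with }c_{ij}\in R.$$
Suppose that $\theta_i\in\mm$ for all $i<j$. Then this equation shows that $\theta_j$ is integral over $R$, so it lies in $R$. The right hand side is now in $\mm$, and therefore so is $\theta_j$. This proves (\ref{small}) by induction.
\end{proof}

With the notation of the lemma, Section~\ref{RR} gives isomorphisms
$$\Theta:K(r)(W)\otimes_{\F_p}M\overset{\simeq}{\longrightarrow}\Omega_F(W)\otimes_RM.$$
In the next statement, $\Omega_F(W)$ is formed over $R$, and its elements are identified with their images in $\Omega_F(W)\otimes_RM$.

\begin{prop}\label{congruence}
Let $W$ be a smooth projective variety over a field of characteristic zero. For all $y\in K(r)(W)$ and $z\in\Omega_F(W)$, the element $\int_Wz\,\Theta(y)$ of $M$ lies in $R$, and
$$\int_Wz\,\Theta(y)\equiv\rk(y)\int_Wz\pmod\mm.$$
\end{prop}

\begin{proof}
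We use induction on $\dim W$. The statement is additive in $y$ and clear for $y=1$. By Properties~\ref{props}(\ref{degree}) we may thus assume that $y=[\tilde Z]$ for a closed subvariety $Z\ne W$, and we must show that the integral lies in $\mm$.

By resolution of singularities there is a projective birational morphism $b:W'\to W$, with $W'$ smooth, such that $b^{-1}(Z)$ is a union of smooth irreducible divisors $i_l:D_l\to W'$. The class $b^*y$ vanishes outside this union. By Properties~\ref{props}(\ref{loc}) it is a combination of classes of smooth varieties that map into the union, and each such variety maps into one of the $D_l$. So
$$b^*y=\sum_l(i_l)_*y_l\qquad\text{with }y_l\in K(r)(D_l).$$
As $b_*$ is surjective, we can write $z=b_*z'$ with $z'\in\Omega_F(W')$. Let $N_l$ be the normal bundle of $D_l$. The projection formula and \eqref{rrdiv} give
$$\int_Wz\,\Theta(y)=\int_{W'}z'\,\Theta(b^*y)
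=\sum_l\sum_{j\ge1}\theta_j\int_{D_l}\big(i_l^*z'\cdot c_1(N_l)^{j-1}\big)\,\Theta(y_l).$$
The class in parentheses belongs to $\Omega_F(D_l)$. By the induction hypothesis, each integral on the right lies in $R$. Each $\theta_j$ lies in $\mm$, and the assertion follows.
\end{proof}

\subsection{A substitute for a rational point}

\begin{theorem}\label{virtual}
Let $X$ be a smooth projective geometrically integral $k$-variety that is $n$-isotropic, and let $1\le r<n$. Then there is a class $\epsilon\in K(r)(X)$ such that
$$\int_{X_L}\epsilon_L\cdot y=\rk(y)$$
for every field extension $L/k$ and every $y\in K(r)(X_L)$.
\end{theorem}

\begin{proof}
Choose $w\in\Omega^*(X)$ such that $a=\int_Xw$ is not in $I(n)$, and apply Lemma~\ref{theta} to $a$. Dividing the image of $w$ by a unit of $R$, we obtain $z\in\Omega_F(X)$ with $\int_Xz=1$. Put
$$\zeta=\Theta^{-1}\big(z\,\td(X)^{-1}\big)\in K(r)(X)\otimes_{\F_p}M.$$
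Let $y\in K(r)(X_L)$. By \eqref{rrpoint} and by Proposition~\ref{congruence}, applied to the variety $X_L$,
\begin{equation}\label{almost}
\int_{X_L}\zeta_L\cdot y=\int_{X_L}z_L\,\Theta(y)\in\rk(y)+\mm.
\end{equation}

Since $\F_p\cap\mm=0$, there is an $\F_p$-linear map $\lambda:M\to\F_p$ with $\lambda(1)=1$ and $\lambda(\mm)=0$. Write $\zeta=\sum\zeta_i\otimes c_i$ with $\zeta_i\in K(r)(X)$ and $c_i\in M$, and put $\epsilon=\sum\lambda(c_i)\zeta_i$. The integrals $\int(\zeta_i)_L\cdot y$ lie in $\F_p$. Hence
$$\int_{X_L}\epsilon_L\cdot y=\lambda\Big(\int_{X_L}\zeta_L\cdot y\Big),$$
and this equals $\rk(y)$ by \eqref{almost}.
\end{proof}

A rational point of $X$ would allow us to specialize cycles from $k(X)$ to $k$. The class $\epsilon$ serves the same purpose.

\begin{theorem}\label{descent}
Let $X$ and $r$ be as in Theorem~\ref{virtual}, let $E=k(X)$, and let $Y$ be a smooth projective $k$-variety. For every $y\in K(r)(Y_E)$ there is $y_1\in K(r)(Y)$ such that
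$$\int_{Y_{\bar E}}y\cdot t=\int_{Y_{\bar E}}y_1\cdot t\qquad\text{for all }t\in K(r)(Y_{\bar E}).$$
\end{theorem}

\begin{proof}
Let $x\in X(E)$ be the point given by the generic point of $X$. For $\omega\in K(r)(X\times Y)$, let $\omega_x\in K(r)(Y_E)$ be the pullback of $\omega_E$ to the fiber over $x$. The map $\omega\mapsto\omega_x$ is surjective. Indeed, a closed subvariety of $Y_E$ is resolved by the generic fiber of a resolution of its closure in $X\times Y$, so we can apply Properties~\ref{props}(\ref{degree}).

Choose $\omega$ with $\omega_x=y$, and put
$$y_1=(\pr_Y)_*(\pr_X^*\epsilon\cdot\omega)\in K(r)(Y).$$
We now compute over $\bar E$. Given $t$, let $\gamma=(\pr_X)_*(\omega\cdot\pr_Y^*t)\in K(r)(X_{\bar E})$. Then
$$\int_{Y_{\bar E}}y_1\cdot t=\int_{X_{\bar E}}\epsilon\cdot\gamma=\rk(\gamma)=x^*\gamma=\int_{Y_{\bar E}}\omega_x\cdot t.$$
The four equalities hold by the projection formula, by Theorem~\ref{virtual}, by \eqref{rank}, and by base change for the smooth projective morphism $\pr_X$.
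\end{proof}

\begin{remark}
If $Y_{\bar k}$ is cellular, the pairing on $K(r)(Y_{\bar E})$ is nondegenerate. The theorem then says that $K(r)(Y)$ and $K(r)(Y_E)$ have the same image in $K(r)(Y_{\bar E})$. For $p=2$ and $X$ a quadric of dimension at least $2^{r+1}-1$, this is due to Lavrenov and Sechin \cite{LS}.
\end{remark}

%==============================================
\section{The case of Chow groups}\label{chowsec}
%==============================================

In this section we deduce the main theorem, and we restate it in a form that is suited to towers of fields.

\subsection{Cycles of small codimension}

Sechin \cite{Sec} showed that Morava $K$-theory determines the Chow groups modulo $p$ in small codimension. We need only a numerical form of this principle, which follows from the grading of $\LL$.

\begin{theorem}\label{chow}
Let $X$ and $Y$ be smooth projective $k$-varieties, with $X$ geometrically integral and $n$-isotropic. Let $E=k(X)$ and $m<p^{n-1}$. For every $y\in\CH^m(Y_E)$ there is $y_0\in\CH^m(Y)$ such that
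$$\deg(y\cdot t)\equiv\deg(y_0\cdot t)\pmod p\qquad\text{for all }t\in\CH_m(Y_{\bar E}).$$
\end{theorem}

\begin{proof}
The case $m=0$ is clear, because $Y_E$ is irreducible. So let $m>0$. Then $n\ge2$, and we put $r=n-1$ and $q=p^r$. Thus $m\le q-1$.

Lift $y$ to $\hat y\in\Omega^m(Y_E)$, and apply Theorem~\ref{descent} to the image of $\hat y$ in $K(r)(Y_E)$. By Properties~\ref{props}(\ref{degree}), the resulting class has the form
$$y_1=c\cdot1+\sum_{Z\ne Y}c_Z[\tilde Z]$$
with integers $c$ and $c_Z$. The classes $\hat y$ and $[\tilde Z]$ have positive codimension, so they pair to zero with the class of an $\bar E$-point. Hence $c\equiv0\pmod p$.

Let $t\in\CH_m(Y_{\bar E})$, and lift it to $\hat t\in\Omega_m(Y_{\bar E})$. By Properties~\ref{props}(\ref{tochow}), the element $\int\hat y\cdot\hat t$ of $\LL_0=\Z$ equals $\deg(y\cdot t)$. On the other hand, $\int[\tilde Z]\cdot\hat t$ lies in $\LL_i$ with $i=m-\codim Z<q-1$. The classifying map of $H_r$ kills it unless $i=0$, in which case it equals $\deg([Z]\cdot t)$. Theorem~\ref{descent} therefore gives
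$$\deg(y\cdot t)\equiv\sum_{\codim Z=m}c_Z\deg([Z]\cdot t)\pmod p.$$
We take $y_0=\sum_{\codim Z=m}c_Z[Z]$.
\end{proof}

\subsection{Conservative extensions}

Call a smooth projective $k$-variety $Y$ {\em inner} if $Y_{\bar k}$ is cellular and the absolute Galois group of $k$ acts trivially on $\CH^*(Y_{\bar k})$. Projective homogeneous varieties under groups of inner type are inner. This includes Severi--Brauer varieties and the orthogonal Grassmannians that occur in Section~\ref{fields}.

For inner $Y$ put $\Ch^*(\bar Y)=\CH^*(Y_{\bar k})/p$. For each extension $E/k$, the variety $Y_E$ is inner and this ring is canonically isomorphic to $\CH^*(Y_{\bar E})/p$. The intersection pairing on it is nondegenerate. A class in $\Ch^*(\bar Y)$ is {\em $E$-rational} if it comes from $\CH^*(Y_E)$.

We say that $E/k$ is {\em $m$-conservative} if, for every inner $k$-variety $Y$, each $E$-rational class of codimension at most $m$ in $\Ch^*(\bar Y)$ is $k$-rational. This property is transitive in towers. It passes to unions of chains, because a cycle is defined over a finitely generated extension.

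\begin{prop}\label{conservative}
Let $m<p^{n-1}$.
\begin{enumerate}
\item\label{consA} If $X$ is a smooth projective geometrically integral $k$-variety that is $n$-isotropic, then $k(X)/k$ is $m$-conservative.
\item\label{consB} Every $n$-isotropic projective $k$-scheme has a point over an $m$-conservative extension of $k$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (\ref{consA}) follows from Theorem~\ref{chow} and the nondegeneracy of the intersection pairing.

For (\ref{consB}), take $k'$ and $V$ as in Lemma~\ref{smooth}. The scheme has a point over $k'(V)$, and $k'(V)/k'$ is $m$-conservative by (\ref{consA}). It remains to treat $k'/k$. If $c\in\Ch^*(\bar Y)$ is the class of a cycle over $k'$, then the norm of that cycle has class $[k':k]\,c$, since the Galois action is trivial. As $[k':k]$ is prime to $p$, the class $c$ is $k$-rational.
\end{proof}

As a first application, we bound the reduction of the index of an algebra. The trace argument in the proof is Karpenko's \cite{Kar13}.

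\begin{cor}\label{index}
Let $D$ be a central division algebra over $k$ whose degree $N$ is a power of $p$. Let $E/k$ be $(p^{n-1}-1)$-conservative; for example, $E=k(X)$ with $X$ as in Theorem~\ref{chow}. Then
$$\ind(D_E)\ge\min(N,p^{n-1}).$$
\end{cor}

\begin{proof}
Let $s=\ind(D_E)$, and suppose that $s<N$ and $s<p^{n-1}$. Let $Y$ be the Severi--Brauer variety of $D$, and let $h$ be the hyperplane class on $Y_{\bar k}\simeq\PP^{N-1}$. Over $E$ the variety $Y$ contains a twisted linear subspace of codimension $s$. So $h^s\in\Ch^s(\bar Y)$ is $E$-rational, and hence $k$-rational. Since $s$ divides $N-s$, there is $c\in\CH^{N-s}(Y)$ whose class is $h^{N-s}$ modulo $p$.

The line bundle $\OO(1,-1)$ descends to $Y\times Y$. Its first Chern class is $h_1-h_2$, and we form the correspondence
$$\pi=(h_1-h_2)^{s-1}\cdot\pr_2^*c\in\CH^{N-1}(Y\times Y).$$
Because $s$ is a power of $p$, over $\bar k$ we have
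$$\pi=\sum_{i=0}^{s-1}a_i\,h_1^ih_2^{N-1-i}\qquad\text{with }a_i\equiv1\pmod p.$$
The $N$-th power of $\pi$ under composition has coefficients $a_i^N\equiv1\pmod N$. Its pullback to the diagonal is a zero-cycle on $Y$ whose degree is congruent to $s$ modulo $N$. But every closed point of $Y$ has degree divisible by $N$, a contradiction.
\end{proof}

%==============================================
\section{$C_n$ fields and their $u$-invariants}\label{fields}
%==============================================

We now construct the fields. As in \cite{Mer}, they are unions of towers.

\subsection{Towers}

\begin{lemma}\label{tower}
Let $\mathcal P$ be a property of extensions of $k$ that holds for $k$ and passes to unions of chains. Let $\Sigma$ be a set of pairs $(d,N)$. Suppose that whenever $E$ satisfies $\mathcal P$ and $(d,N)\in\Sigma$, each form over $E$ of degree $d$ in $N$ variables has a nontrivial zero over some extension of $E$ that satisfies $\mathcal P$. Then there is an extension $K/k$ satisfying $\mathcal P$ over which all forms of the types in $\Sigma$ have nontrivial zeros.
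\end{lemma}

\begin{proof}
Let $E$ satisfy $\mathcal P$, and well-order the forms over $E$ of the types in $\Sigma$. Adjoin zeros one form at a time, taking unions at limit stages. This gives an extension $E^+$ that satisfies $\mathcal P$ and over which all these forms have nontrivial zeros. Let $K$ be the union of $k\subset k^+\subset k^{++}\subset\cdots$. Every form over $K$ is defined over a term of this sequence.
\end{proof}

\begin{theorem}\label{closure}
Let $n\ge1$. Every field $k$ of characteristic zero has a $(p^{n-1}-1)$-conservative extension $K$ that is a $C_n$ field. All central division algebras over $k$ of degree dividing $p^{n-1}$ remain division algebras over $K$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{tower} to the pairs with $N>d^n$, with $\mathcal P$ the property of being $(p^{n-1}-1)$-conservative over $k$. Its hypothesis holds by Lemma~\ref{systems} and Proposition~\ref{conservative}(\ref{consB}). The last assertion follows from Corollary~\ref{index}.
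\end{proof}

\subsection{Reminders on quadratic forms}

For the rest of this section $p=2$. We use two results of Vishik.

\begin{properties}\label{vishik}
\begin{enumerate}
\item\label{mtl} If $Q$ is a smooth projective quadric over a field $E$ of characteristic zero and $2m<\dim Q$, then $E(Q)/E$ is $m$-conservative \cite[\S3]{Vi07}.
\item\label{edi} Let $\varphi$ be a nondegenerate quadratic form of dimension $2^r+1$, with $r\ge3$, over a field $E$ of characteristic zero. Its {\em elementary discrete invariant} records which of finitely many classes modulo $2$, the elementary classes, are $E$-rational. These classes live on the Grassmannians of totally isotropic subspaces of $\varphi$, and their codimension is at most $2^r-1$, the dimension of the quadric of $\varphi$. In \cite[\S5]{Vi09} a condition on this invariant is given with the following three properties. It holds for the generic form $\langle a_1,\dots,a_{2^r+1}\rangle$ over $k(a_1,\dots,a_{2^r+1})$. It implies that $\varphi$ is anisotropic. It passes from $\varphi$ to $\varphi_{E(Q)}$ whenever $Q$ is the quadric of a nondegenerate form over $E$ of dimension greater than $2^r+1$.
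\end{enumerate}
\end{properties}

For even values of $u$ a single class suffices, as in \cite{Vi09}.

\begin{lemma}\label{witness}
Let $d\ge1$ and $k_1=k(a_1,b_1,\dots,a_d,b_d)$, where the $a_i$ and $b_i$ are variables. There are a nondegenerate quadratic form $\varphi$ of dimension $2d+2$ over $k_1$, an inner $k_1$-variety $Y$, and a class in $\Ch^d(\bar Y)$ that is not $k_1$-rational but is rational over every extension of $k_1$ over which $\varphi$ is isotropic.
\end{lemma}

\begin{proof}
The algebra $A=(a_1,b_1)\otimes\dots\otimes(a_d,b_d)$ is a division algebra of degree $2^d$. There is a form $\varphi$ of dimension $2d+2$ with trivial discriminant and Clifford invariant $[A]$; see \cite[\S38]{EKM}. Let $Y$ be one of the two components of the variety of totally isotropic subspaces of dimension $d+1$. The residue field of a closed point of $Y$ splits $\varphi$, hence also $A$. So every zero-cycle on $Y$ has degree divisible by $2^d$.

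By \cite[\S86]{EKM} there are classes $e_i\in\CH^i(Y_{\bar k_1})$, for $1\le i\le d$, with the following properties. The product $e_1\cdots e_d$ has degree $1$. Up to sign, $2e_i$ is the $i$-th Chern class of the tautological bundle, so it is defined over $k_1$. Finally, $e_d$ is the class of the variety of subspaces that contain a given isotropic vector. Thus $e_d$ is rational whenever $\varphi$ is isotropic.

Suppose that $e_d+2c$ were defined over $k_1$ for some $c$. Then $(2e_1)\cdots(2e_{d-1})(e_d+2c)$ would be the class of a zero-cycle on $Y$, and its degree would be an odd multiple of $2^{d-1}$. This is impossible, so $e_d$ modulo $2$ is not $k_1$-rational.
\end{proof}

\subsection{Values of the $u$-invariant}

\begin{theorem}\label{uinv}
Let $1\le u\le2^n$, and suppose that $u$ is even or that $u=2^r+1$ with $r\ge3$. Then every field $k$ of characteristic zero is contained in a $C_n$ field of $u$-invariant $u$.
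\end{theorem}

\begin{proof}
For $u=2$ take $\bar k(t)$, which is $C_1$ by Tsen's theorem. So let $u\ge4$. Let $\Sigma$ consist of the pair $(2,u+1)$ and all pairs $(e,N)$ with $N>e^n$. A field over which all forms of these types have nontrivial zeros is $C_n$ and has $u$-invariant at most $u$. We must find such a field with an anisotropic form of dimension $u$. In applying Lemma~\ref{tower} to the pair $(2,u+1)$ we need only consider nondegenerate forms, since the others are isotropic.

Suppose first that $u=2d+2$. The inequality $u\le2^n$ says that $d<2^{n-1}$. Take $k_1$ and $\varphi$ as in Lemma~\ref{witness}, and let $\mathcal P$ be the property of being $d$-conservative over $k_1$. Let $E$ satisfy $\mathcal P$. A form over $E$ of degree $e$ in more than $e^n$ variables has a nontrivial zero over a $d$-conservative extension of $E$, by Lemma~\ref{systems} and Proposition~\ref{conservative}(\ref{consB}). A nondegenerate quadratic form in $u+1$ variables defines a quadric $Q$ of dimension $2d+1$, and $E(Q)/E$ is $d$-conservative by Properties~\ref{vishik}(\ref{mtl}). So Lemma~\ref{tower} applies and gives a field $K$ that is $d$-conservative over $k_1$. The class in Lemma~\ref{witness} is not $K$-rational. Hence $\varphi_K$ is anisotropic.

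Now suppose that $u=2^r+1$. Then $r\le n-1$, so $m=2^r-1$ satisfies $m<2^{n-1}$. Let $\varphi$ be the generic form of dimension $u$, over $k_1=k(a_1,\dots,a_u)$. Let $\mathcal P$ be the property of $E/k_1$ that $\varphi_E$ satisfies the condition in Properties~\ref{vishik}(\ref{edi}). It holds for $k_1$. It passes to unions of chains, since the finitely many elementary classes that are rational over the union are rational over a member of the chain. It is preserved by function fields of quadrics in $u+1$ variables. It is also preserved by $m$-conservative extensions, because these do not change the elementary discrete invariant. By Lemma~\ref{systems} and Proposition~\ref{conservative}(\ref{consB}), Lemma~\ref{tower} again applies. The resulting field $K$ satisfies $\mathcal P$, so $\varphi_K$ is anisotropic.
\end{proof}

%==============================================
\section{Examples}\label{examples}
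%==============================================

In this section we spell out the first cases of Theorem~\ref{uinv}. We then show that the bounds in Theorems~\ref{chow} and~\ref{virtual} cannot be relaxed in general.

\begin{example}
No field has $u$-invariant $3$, $5$ or $7$ \cite[Chapter~XI, \S6]{Lam}, and algebraically closed fields have $u$-invariant $1$. So the $u$-invariants of $C_3$ fields of characteristic zero are exactly $1,2,4,6,8$. For $C_4$ fields, Theorem~\ref{uinv} adds the values $9,10,12,14,16$. It says nothing about $11$, $13$ and $15$.
\end{example}

\begin{example}\label{sharp}
Let $p=2$ and $d=2^{n-1}$, and take $k_1$, $\varphi$ and $Y$ as in Lemma~\ref{witness}. The form $\varphi$ has dimension $2^n+2$, so its quadric $X$ is $n$-isotropic by Lemma~\ref{systems}. The class given by Lemma~\ref{witness} has codimension $2^{n-1}$. It is rational over $k_1(X)$ but not over $k_1$. So for $p=2$ and every $n$, Theorem~\ref{chow} fails for $m=p^{n-1}$.
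\end{example}

\begin{example}
Theorem~\ref{virtual} fails for $r=n$. Let $p=2$, and let $X$ be a conic without a rational point; it is $1$-isotropic. A class $\epsilon\in K(1)(X)$ is the sum of a constant $c$ and of classes of closed points. The closed points have even degree, so they pair to zero with all classes over $\bar k$. If $\epsilon$ had the property in the theorem, pairing it with a $\bar k$-point would give $c=0$. But then $\int_X\epsilon=0$, whereas $\rk(1)=1$.
\end{example}

\begin{example}
In Proposition~\ref{conservative}(\ref{consB}) one cannot simply take the function field of a singular variety. Let $p=2$, and view an anisotropic ternary quadratic form as a form in $N>2^n$ variables, with $n\ge2$. The resulting cone is $n$-isotropic. Its function field splits a quaternion division algebra, so it is not $1$-conservative, by Corollary~\ref{index}. In this case the variety $V$ of Lemma~\ref{smooth} maps into the vertex of the cone.
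\end{example}

\end{document}
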